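\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,hypertexnames=false]{hyperref}

\counterwithin*{section}{part}
\renewcommand{\thepart}{\arabic{part}}
\renewcommand{\thesection}{\arabic{part}.\arabic{section}}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\uV}{{\underline V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sU}{\mathscr{U}}
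\newcommand{\sG}{\mathscr{G}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Rm}{Rm}

\title{Balanced Jacobi fields and generic finiteness of minimal surfaces in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A generic Riemannian metric has only countably many closed minimal surfaces.
Are there only finitely many of bounded genus and area?
In higher codimension the obstacle is that minimal surfaces might accumulate at a branched cover of another one.
This article proves that the answer is yes on every closed manifold of dimension at least five.
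In particular, the energies of harmonic $2$--spheres in such a manifold generically form a discrete set.
The proof adapts the equivariant Brill--Noether theory behind the super-rigidity of $J$--holomorphic maps.
The literal analogue of super-rigidity fails for every unstable embedded minimal surface,
but it holds generically for those Jacobi fields which exert no force on the branch points.
\end{abstract}

\section*{Introduction}

Let $(T_z)_{z\in\R^k}$ be a smooth family of symmetric bilinear forms on a finite-dimensional Euclidean space.
The equation
\[
  T_z(w,\cdot)=0 \quad\text{with}\quad w\neq0
\]
typically has solutions along a hypersurface in $\R^k$, and no small perturbation of the family removes them.
Matters change if one adds the $k$ equations
\[
  \partial_zT_z(w,w)=0.
\]
Together these say that zero is a critical value of the Rayleigh quotient $T_z(w,w)/|w|^2$.
By Sard's theorem, subtracting almost any multiple of the inner product removes all solutions, however large $k$ is.
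This article is about a geometric problem in which $z$ records the branch points of a covering map and the additional equations are a balancing law.

For a generic metric on a closed manifold, all closed geodesics and their iterates are non-degenerate \cite{Abr70,Ano82}.
Hence only finitely many closed geodesics have length below a given bound.
For closed minimal surfaces and a generic metric the corresponding questions are:
\begin{enumerate}
\item Is every minimal surface which is not a multiple cover immersed and non-degenerate?
\item Are there only finitely many minimal surfaces of bounded genus and area?
\item Do the energies of the harmonic $2$--spheres form a discrete set?
\end{enumerate}
The first question was answered by White \cite{Whi91,Whi17} and Moore \cite{Moo06,Moo17}.
Their theorems imply that the set of minimal surfaces is countable, and \cite{Whi17} also controls unbranched covers.
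For embedded surfaces in $3$--manifolds, the second question is answered by combining \cite{Whi17} with Sharp's compactness theorem \cite{Sha17} and the index bound of \cite{EM08}; see also \cite{CS85,Car17,CKM17}.
That argument depends on the sheets of an embedded hypersurface being ordered, which prevents branching.
In higher codimension branching cannot be ignored and, as far as we know, the second and third questions have remained open.
The third is the generic counterpart of the conjecture that these energies are discrete for every real analytic metric \cite{Lin99}.
Rupflin \cite{Rup23} has excluded the first possible accumulation point, twice the least energy, for generic $3$--manifolds.

We answer the second and third questions affirmatively for every closed manifold of dimension at least five.
For given bounds on genus and area, finiteness holds on an open and dense set of metrics.
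The precise statements are Theorem~\ref{Thm_Finiteness} and Corollary~\ref{Cor_Spectrum}.

The method comes from Wendl's proof of the super-rigidity conjecture \cite{Wen23}, in the form given to it by Doan and Walpuski \cite{DW20}.
They replace a branched cover by a Euclidean local system on the base with monodromy around $s$ points.
They treat these points as $2s$ further parameters, and they estimate the size of the Brill--Noether locus on which the twisted operator has a kernel.
Their theory has since been used for unbranched covers of minimal tori \cite{Bag24} and for Laplace-type operators with finite symmetry \cite{MS26}.
To apply it to branched covers of minimal surfaces we make two changes:
\begin{enumerate}
\item
In \cite{DW20} twisting lowers the index by at least $2s$, and this compensates for the new parameters.
The Jacobi operator is self-adjoint, so there is no such gain.
In fact, its Brill--Noether loci are often non-empty (Proposition~\ref{Prop_NonEmpty}).
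We show instead that the Jacobi fields produced by accumulating minimal surfaces satisfy $2s$ additional equations (Theorem~\ref{Thm_Criterion}).
This requires no description of the necks which form near the branch points.
\item
These equations say that the second variation of area is stationary as a function of the branch points.
Because of this variational structure, Petri's condition is needed only for tensors of the form $v\otimes v$, where it is trivial.
\end{enumerate}

Several ingredients are borrowed from elsewhere.
Rescaling in the normal direction to obtain a kernel element is standard for minimal hypersurfaces \cite{Sha17} and for $J$--holomorphic curves \cite{Tau96,Zin11}.
Inner variations of multi-valued functions go back to Almgren \cite{Alm00}; minimizing multi-valued Jacobi fields are studied in \cite{Stu19}.
Critical points of eigenvalues as functions of branch points appear in \cite{BNNT14,TW24}.
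The conformal perturbation which shifts the Jacobi operator is taken from \cite{Whi17}.

Part~\ref{Part_Theory} contains the linear theory and Part~\ref{Part_Application} the application.
In dimensions three and four our argument excludes accumulation at embedded surfaces, but it does not prove finiteness; see Remark~\ref{Rmk_Limits}.

\part{Brill--Noether theory with moving branch points}
\label{Part_Theory}

In this part $\Sigma$ is a closed, connected surface, not necessarily orientable, and $N$ is a real vector bundle of positive rank over $\Sigma$.

\section{Twisted Jacobi fields}

\begin{definition}
A \textbf{Jacobi datum} $\fa$ consists of a Riemannian metric $h$ on $\Sigma$, a Euclidean metric and an orthogonal connection $\nabla$ on $N$, and a symmetric endomorphism $R$ of $N$.
Its \textbf{Jacobi operator} is $L:=\nabla^*\nabla-R$.
Its \textbf{Lagrangian} is the quadratic form
\[
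  q(y,P):=|P|^2-\ip{Ry}{y}
  \quad\text{on}\quad
  J:=N\oplus\Hom(T\Sigma,N).
\]
For $t\in\R$, the datum $\fa+t$ is obtained by replacing $R$ with $R+t$.
\end{definition}

Jacobi data are given the $C^\infty$ topology.
The bundle $J$ is identified with the bundle of $1$--jets of sections of $N$ by $jv:=(v,\nabla v)$.

\begin{definition}
A \textbf{twist} $(Z,\uV)$ consists of a finite, possibly empty, subset $Z\subset\Sigma$ and a Euclidean vector bundle $\uV$ over $\Sigma\setminus Z$ with a flat orthogonal connection whose monodromy group is finite.
\end{definition}

In the language of \cite{DW20}, this is a Euclidean local system on an orbifold with underlying space $\Sigma$.
In a local parallel orthonormal frame of $\uV$, a section of $N\otimes\uV$ is a tuple of sections of $N$.
Applying $L$ to each entry defines the twisted operator $L^\uV$.
Summing over the entries extends every quadratic form on $J$ to $J\otimes\uV$.

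\begin{example}
\label{Ex_Cover}
Let $\pi\colon\tilde\Sigma\to\Sigma\setminus Z$ be a finite covering map, with $\tilde\Sigma$ not necessarily connected.
Then $\uV:=\pi_*\underline\R$ defines a twist.
Sections of $\pi^*N$ are the same as sections of $N\otimes\uV$, and $\pi^*L$ corresponds to $L^\uV$.
The integral of a quadratic expression in $jv$ is the same in both descriptions.
\end{example}

\begin{definition}
Let $H(\uV)$ be the Hilbert space of those sections $v$ of $N\otimes\uV$ over $\Sigma\setminus Z$ for which $v$ and $\nabla v$ are square-integrable.
Define a symmetric bilinear form $Q$ on $H(\uV)$ by
\[
  Q(v,v):=\int_\Sigma q(jv).
\]
A \textbf{twisted Jacobi field} is an element $v\in H(\uV)$ with $Q(v,\cdot)=0$.
\end{definition}

Up to equivalence of norms, $H(\uV)$ is independent of $\fa$.
A bounded symmetric bilinear form on a Hilbert space is called Fredholm if the associated self-adjoint operator is.

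\begin{prop}
\label{Prop_Sobolev}
For every twist the following hold:
\begin{enumerate}
\item The inclusion $H(\uV)\hookrightarrow L^2$ is compact. In particular, $Q$ is Fredholm.
\item An element $v\in H(\uV)$ is a twisted Jacobi field if and only if it is smooth and satisfies $L^\uV v=0$ on $\Sigma\setminus Z$.
\end{enumerate}
\end{prop}

\begin{proof}
By Kato's inequality, $|v|\in W^{1,2}(\Sigma\setminus Z)=W^{1,2}(\Sigma)\subset L^4(\Sigma)$.
Hence the integral of $|v|^2$ over the $\delta$--neighborhood of $Z$ is at most $C\delta\|v\|_{H(\uV)}^2$.
Rellich's theorem on the complement now gives (1).

The truncations $\min\{1,k/|w|\}\,w$ show that bounded sections are dense in $H(\uV)$.
Logarithmic cut-off functions vanish near $Z$, tend to one pointwise on $\Sigma\setminus Z$, and have derivatives tending to zero in $L^2$.
Multiplying bounded sections by them shows that sections with compact support in $\Sigma\setminus Z$ are dense.
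This and elliptic regularity give (2).
\end{proof}

\section{Forces}

Let $\Psi$ be a vector bundle automorphism of $N$ covering a diffeomorphism $\psi$ of $\Sigma$.
It acts linearly on $1$--jets, and we denote this action by $j\mapsto\Psi\cdot j$.
It also induces an isomorphism $\Psi_*\colon H(\uV)\to H(\psi_*\uV)$, and
\begin{equation}
\label{Eq_PushForward}
  Q(\Psi_*v,\Psi_*v)=\int_\Sigma q(\Psi\cdot jv)\,|\det\rd\psi|.
\end{equation}

\begin{definition}
\label{Def_qX}
Let $X$ be a vector field on $\Sigma$ with flow $\psi_t$.
Denote by $\tilde X$ its horizontal lift to $N$.
The flow $\Psi_t$ of $\tilde X$ is parallel transport along the flow lines of $X$.
Define a quadratic form $q_X$ on $J$ by
\[
  q_X(j):=\frac{\rd}{\rd t}\Big|_{t=0}q(\Psi_t\cdot j)\,|\det\rd\psi_t|.
\]
\end{definition}

If $v$ is a smooth local section, then the derivative of $(\Psi_t)_*v$ at $t=0$ is $-\nabla_Xv$.
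Therefore,
\begin{equation}
\label{Eq_Noether}
  q_X(jv)=\Div\big(q(jv)X\big)-2\big(\ip{\nabla v}{\nabla\nabla_Xv}-\ip{Rv}{\nabla_Xv}\big).
\end{equation}
Let $F$ be the curvature of $\nabla$ and let $(e_1,e_2)$ be an orthonormal frame.
Expanding \eqref{Eq_Noether} gives
\[
  q_X(y,P)=q(y,P)\Div X+2\sum_{a=1}^2\ip{Pe_a}{F(X,e_a)y-P\nabla_{e_a}X}-\ip{(\nabla_XR)y}{y}.
\]
In particular,
\begin{equation}
\label{Eq_qXBound}
  |q_X(j)|\leq C\big(|X|+|\nabla X|\big)|j|^2.
\end{equation}

\begin{prop}
\label{Prop_Force}
For every twisted Jacobi field $v$ there are unique covectors $\mathbf f_p(v)\in T_p^*\Sigma$, $p\in Z$, such that every vector field $X$ satisfies
\[
  \int_\Sigma q_X(jv)=\sum_{p\in Z}\ip{\mathbf f_p(v)}{X(p)}.
\]
\end{prop}

\begin{proof}
The left-hand side is linear in $X$, so we have to show that it vanishes if $X|_Z=0$.
If $X$ vanishes near $Z$, then by \eqref{Eq_Noether} it equals $-2Q(v,\nabla_Xv)=0$.
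In general, choose functions $\chi_r$ which are supported in the $r$--neighborhood of $Z$, equal one near $Z$, and satisfy $|\chi_r|+r|\rd\chi_r|\leq C$.
Replacing $X$ with $\chi_rX$ does not change the integral.
If $X|_Z=0$, then $\chi_rX$ stays bounded in $C^1$ as $r\to0$.
Since $jv\in L^2$, the integral tends to zero by \eqref{Eq_qXBound}.
\end{proof}

\begin{definition}
The covector $\mathbf f_p(v)$ is the \textbf{force} exerted by $v$ on $p$.
A twisted Jacobi field is \textbf{balanced} if all of its forces vanish.
A Jacobi datum is \textbf{weakly super-rigid} if, for every twist, zero is the only balanced twisted Jacobi field.
\end{definition}

\begin{remark}
\label{Rmk_NonDegenerate}
If $Z=\varnothing$, then every twisted Jacobi field is balanced.
Hence weak super-rigidity implies that $L$ and its pullbacks by finite unbranched covering maps are invertible.
\end{remark}

\begin{prop}
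\label{Prop_Stationary}
Let $v$ be a balanced twisted Jacobi field.
Every smooth path $(\Psi_t)$ of automorphisms of $N$ with $\Psi_0=\mathrm{id}$ satisfies
\[
  \frac{\rd}{\rd t}\Big|_{t=0}Q\big((\Psi_t)_*v,(\Psi_t)_*v\big)=0.
\]
\end{prop}

\begin{proof}
The integrand in \eqref{Eq_PushForward} is a quadratic form in $jv$ whose coefficients are smooth in $t$ and on all of $\Sigma$.
We may therefore differentiate under the integral sign.
The result depends linearly on the vector field $\partial_t\Psi_t|_{t=0}$ on $N$.
This vector field is the sum of a horizontal lift $\tilde X$ and a vertical field $y\mapsto By$, with $B$ an endomorphism of $N$.
The first summand contributes $\int_\Sigma q_X(jv)=0$.
The second contributes $2Q(v,Bv)=0$.
\end{proof}

\section{Balanced Brill--Noether loci}

\begin{definition}
Let $\sP$ be a metrizable space and let $(\fa_p)_{p\in\sP}$ be a continuous family of Jacobi data.
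The family is \textbf{scalar flexible} if for every $p\in\sP$ there is a continuous path $(p_t)_{|t|<t_0}$ in $\sP$ with $p_0=p$ and $\fa_{p_t}=\fa_p+t$.
\end{definition}

\begin{theorem}
\label{Thm_Meager}
If $(\fa_p)_{p\in\sP}$ is scalar flexible, then the set of $p\in\sP$ for which $\fa_p$ is not weakly super-rigid is meager.
\end{theorem}

The proof needs two preparations.
The first organizes all twists into countably many finite-dimensional families.

\begin{definition}
A \textbf{chart of twists} consists of a twist $(Z,\uV)$ and a smooth family $(\Phi_z)_{z\in\R^{2s}}$, $s:=\#Z$, of automorphisms of $N$ covering diffeomorphisms $\phi_z$.
The chart \textbf{contains} the twists isomorphic to $(\phi_z(Z),(\phi_z)_*\uV)$ for some $z$ with $|z|\leq1$.
\end{definition}

\begin{prop}
\label{Prop_Charts}
There are countably many charts which together contain every twist.
\end{prop}

\begin{proof}
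Given $Z$, choose vector fields $X_1,\dots,X_{2s}$ whose restrictions to $Z$ form a basis of $\bigoplus_{p\in Z}T_p\Sigma$.
Let $\phi_z$ be the time-one flow of $\sum_kz_kX_k$, and lift it to $N$ using an auxiliary connection.
By the inverse function theorem, the sets $\phi_z(Z)$ with $|z|\leq1$ fill a neighborhood of $Z$ in the space of $s$--element subsets of $\Sigma$.
Countably many such neighborhoods cover this space.
Since $\pi_1(\Sigma\setminus Z)$ is finitely generated, it has countably many orthogonal representations with finite image, up to isomorphism.
Thus there are only countably many choices of $\uV$ for each $Z$.
\end{proof}

The second preparation extends the observation from the introduction to Fredholm forms.
It uses the Schur complement by which \cite[Section 1.1]{DW20} describes Brill--Noether loci locally.

\begin{lemma}
\label{Lem_Sard}
Let $(Q_z)_{z\in\R^k}$ and $(G_z)_{z\in\R^k}$ be smooth families of bounded symmetric bilinear forms on a Hilbert space $H$.
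Suppose that $G_z(w,w)>0$ for $w\neq0$, and that $T_{z,t}:=Q_z-tG_z$ is Fredholm for all $(z,t)$.
Then the set of $t\in\R$ for which there are $z\in\R^k$ and $w\in H\setminus\{0\}$ with
\begin{equation}
\label{Eq_Critical}
  T_{z,t}(w,\cdot)=0\quad\text{and}\quad(\partial_zT_{z,t})(w,w)=0
\end{equation}
has measure zero.
\end{lemma}

\begin{proof}
Since $\R^{k+1}$ is second countable, it suffices to consider $(z,t)$ in a small open neighborhood $U$ of a given point $(z_0,t_0)$.
Set $K:=\ker T_{z_0,t_0}$.
Choose $U$ so that the restriction of $T_{z,t}$ to $K^\perp$ is invertible for $(z,t)\in U$.
For $\kappa\in K$ let $E_{z,t}\kappa$ be the unique element of $\kappa+K^\perp$ which is $T_{z,t}$--orthogonal to $K^\perp$.
It depends smoothly on $(z,t)$.
Define a form on the finite-dimensional space $K$ by
\[
  \sS_{z,t}(\kappa,\kappa'):=T_{z,t}(E_{z,t}\kappa,E_{z,t}\kappa').
\]
Then $\ker T_{z,t}=E_{z,t}(\ker\sS_{z,t})$.
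The derivatives of $E_{z,t}\kappa$ with respect to $z$ and $t$ lie in $K^\perp$.
Therefore, with $w:=E_{z,t}\kappa$,
\[
  (\partial_z\sS_{z,t})(\kappa,\kappa)=(\partial_zT_{z,t})(w,w)
  \quad\text{and}\quad
  (\partial_t\sS_{z,t})(\kappa,\kappa)=-G_z(w,w).
\]
The last expression is negative for $\kappa\neq0$.
Hence
\[
  W:=\{(z,t,\kappa)\in U\times K:|\kappa|=1\text{ and }\sS_{z,t}(\kappa,\kappa)=0\}
\]
is a smooth finite-dimensional manifold.

After scaling $w$, a solution of \eqref{Eq_Critical} with $(z,t)\in U$ defines a point of $W$.
At this point the differential of $(z,t,\kappa)\mapsto\sS_{z,t}(\kappa,\kappa)$ is a non-zero multiple of $\rd t$.
It is therefore a critical point of the function $t\colon W\to\R$.
Sard's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Meager}]
Fix a chart of twists $c$.
Pull back the form $Q$ and the $L^2$ inner product of $\fa_p$ by $(\Phi_z)_*$.
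This gives forms $Q_{p,z}$ and $G_{p,z}$ on the fixed Hilbert space $H(\uV)$.
By \eqref{Eq_PushForward} they are smooth in $z$, and $Q_{p,z}$ and $\partial_zQ_{p,z}$ are norm-continuous in $(p,z)$.
Define the \textbf{balanced Brill--Noether locus} of $c$ by
\[
  \sP_c:=\left\{p\in\sP:
  \begin{array}{l}
    \text{there are }|z|\leq1\text{ and }w\neq0\text{ with}\\
    Q_{p,z}(w,\cdot)=0\text{ and }(\partial_zQ_{p,z})(w,w)=0
  \end{array}\right\}.
\]
If $\fa_p$ has a non-zero balanced Jacobi field for a twist contained in $c$, then $p\in\sP_c$.
This is Proposition~\ref{Prop_Stationary} for the paths $\Psi_t=\Phi_{z+t\dot z}\Phi_z^{-1}$.
By Proposition~\ref{Prop_Charts}, it remains to show that $\sP_c$ is closed and has empty interior.

Let $p_i\in\sP_c$ converge to $p$.
Choose corresponding $z_i$ and $w_i$ with $\|w_i\|_{H(\uV)}=1$.
Along a subsequence $z_i\to z$, and so $Q_{p,z}(w_i,\cdot)\to0$ in norm.
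Since $Q_{p,z}$ is Fredholm, a further subsequence of $(w_i)$ converges strongly.
Its limit shows that $p\in\sP_c$.

Finally, let $p\in\sP$ and let $(p_t)$ be a path provided by scalar flexibility.
Then $Q_{p_t,z}=Q_{p,z}-tG_{p,z}$.
By Proposition~\ref{Prop_Sobolev} and Lemma~\ref{Lem_Sard}, $p_t\notin\sP_c$ for almost every $t$.
Thus $p$ is not an interior point of $\sP_c$.
\end{proof}

\setcounter{section}{0}
\renewcommand{\thesection}{\arabic{part}.\Alph{section}}
\section{The failure of super-rigidity}

The following result explains why the balancing condition cannot be omitted.
Nothing in Part~\ref{Part_Application} depends on it.

\begin{prop}
\label{Prop_NonEmpty}
If $L$ has a negative eigenvalue, then there is a non-zero twisted Jacobi field for a twist $(Z,\uV)$ of rank one with $Z\neq\varnothing$ and monodromy $-1$ around every point of $Z$.
\end{prop}

\begin{proof}
Call such twists odd.
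For small $r>0$, choose a maximal $r$--separated subset of $\Sigma$ and discard one point if its cardinality is odd.
Denote the result by $Z_1$.
The balls $B_{3r}(p)$, $p\in Z_1$, cover $\Sigma$ with overlap bounded independently of $r$.

Let $(Z_1,\uV)$ be any odd twist and let $v\in H(\uV)$.
The holonomy of $N\otimes\uV$ along a circle of radius less than $r/2$ about $p\in Z_1$ is close to $-1$.
Integrating the resulting Poincar\'e inequalities on these circles gives
\[
  \int_{B_{r/2}(p)}|v|^2\leq Cr^2\int_{B_{r/2}(p)}|\nabla v|^2.
\]
The ordinary Poincar\'e inequality for $|v|$ extends this estimate to $B_{3r}(p)$.
Summing over $p$ gives $\|v\|_{L^2}\leq Cr\|\nabla v\|_{L^2}$.
Fix $r$ so small that $Q$ is positive definite for every odd twist $(Z_1,\uV)$.

Cutting off an eigensection of $L$ logarithmically yields a section $v_0$ of $N$ which vanishes on a disc $D$ and has $Q(v_0,v_0)<0$.
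Choose $Z_0$ in the interior of $D$ with $\#Z_0=\#Z_1$.
This number is even, so there is an odd twist $(Z_0,\uV_0)$ which is trivial outside $D$.
For this twist $Q$ has a negative direction.

Choose an isotopy of $\Sigma$ carrying $Z_0$ to $Z_1$, lift it to $N$, and push $\uV_0$ forward along it.
By \eqref{Eq_PushForward}, the lowest eigenvalue of $Q$ with respect to the $L^2$ inner product varies continuously.
It starts negative and ends positive, so it vanishes at some time.
\end{proof}

\renewcommand{\thesection}{\arabic{part}.\arabic{section}}
\part{Application to minimal surfaces}
\label{Part_Application}

In this part $M$ is a closed manifold of dimension $n\geq3$.
The space $\Met(M)$ of smooth Riemannian metrics carries the $C^\infty$ topology.
It is a second countable, metrizable Baire space.

\section{The finiteness problem}

\begin{definition}
Let $g\in\Met(M)$.
A \textbf{minimal map} is a non-constant, weakly conformal, harmonic map $u\colon S\to(M,g)$ from a closed, connected Riemann surface.
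It is an immersion away from finitely many branch points.
Its \textbf{genus} is that of $S$.
Its \textbf{area} is that of $u^*g$, and it agrees with the energy of $u$.
For $\gamma\in\N_0$ and $\Lambda>0$ set
\[
  \sM(g;\gamma,\Lambda):=\{\im u: u\text{ is a minimal map of genus at most }\gamma\text{ and area at most }\Lambda\}.
\]
\end{definition}

Non-orientable minimal surfaces are included by way of their orientation covers.

\begin{definition}
Let $\Sigma\subset(M,g)$ be an embedded minimal surface; these are always taken to be closed and connected.
Identify $N:=TM|_\Sigma/T\Sigma$ with $T\Sigma^\perp$, and denote the shape operator in the direction $y\in N$ by $A_y$.
The \textbf{Jacobi datum of $\Sigma$} consists of the induced metrics, the normal connection, and the endomorphism $R$ given by
\[
  \ip{Ry}{y}:=|A_y|^2+\sum_{a=1}^2\ip{\Rm(e_a,y)y}{e_a}.
\]
For the trivial twist, $Q$ is the second variation of area.
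The surface is \textbf{non-degenerate} if $\ker L=0$, and \textbf{weakly super-rigid} if its Jacobi datum is.
\end{definition}

Here is the main result.

\begin{theorem}
\label{Thm_Finiteness}
Suppose that $n\geq5$.
For every $\gamma\in\N_0$ and $\Lambda>0$ there is an open and dense set of $g\in\Met(M)$ for which $\sM(g;\gamma,\Lambda)$ is a finite set of pairwise disjoint, non-degenerate, embedded minimal surfaces.
In particular, for a comeager set of metrics, $\sM(g;\gamma,\Lambda)$ is finite for all $\gamma$ and $\Lambda$.
\end{theorem}

\begin{cor}
\label{Cor_Spectrum}
Suppose that $n\geq5$.
Denote by $\Xi(g)$ the set of energies of harmonic maps $S^2\to(M,g)$.
For every $\Lambda>0$, the set $\Xi(g)\cap[0,\Lambda]$ is finite for an open and dense set of metrics.
For a comeager set of metrics, $\Xi(g)$ has no accumulation point in $\R$.
\end{cor}

\begin{cor}
\label{Cor_Negative}
Suppose that $n\geq5$.
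For a comeager set of the metrics of negative sectional curvature on $M$, the minimal maps of any given genus have only finitely many images.
\end{cor}

Theorem~\ref{Thm_Finiteness} is deduced from the next two results, which hold for all $n\geq3$.

\begin{theorem}
\label{Thm_Generic}
For a comeager set of $g\in\Met(M)$, every embedded minimal surface is weakly super-rigid.
\end{theorem}

\begin{theorem}
\label{Thm_Criterion}
Let $g_i\to g$ in $\Met(M)$, and let $\Sigma$ be an embedded surface which is minimal for $g$ and for every $g_i$.
Let $u_i\colon S_i\to(M,g_i)$ be minimal maps of bounded genus and area.
Suppose that the numbers
\[
  \varepsilon_i:=\max_{S_i}\dist_{g_i}(u_i,\Sigma)
\]
are positive and tend to zero.
Then $\Sigma$ is not weakly super-rigid with respect to $g$.
\end{theorem}

We use the following three known theorems.

\begin{theorem}[White \cite{Whi91,Whi17}]
\label{Thm_White}
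For a comeager set of $g\in\Met(M)$, every embedded minimal surface is non-degenerate.
\end{theorem}

\begin{theorem}[{Moore \cite{Moo06}, \cite[Chapter 5]{Moo17}; see also White \cite{Whi19}}]
\label{Thm_Moore}
Suppose that $n\geq5$.
For a comeager set of $g\in\Met(M)$, the image of every minimal map is an embedded minimal surface, and any two such images are equal or disjoint.
\end{theorem}

In the references this is phrased as follows.
Every minimal map is a branched cover of a prime one, whose domain may be non-orientable \cite{GOR73}.
For a generic metric, prime minimal surfaces have no branch points, and they meet themselves and each other transversely.%
\footnote{Moore works with Sobolev completions of $\Met(M)$ of arbitrarily high order.
Bounding the domain, the derivative of the map, and its somewhere injectivity writes the exceptional set as a countable union of closed sets.
A closed set which is nowhere dense in each of these completions is also nowhere dense in $\Met(M)$.}
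For $n\geq5$, transverse surfaces do not meet at all.

\begin{theorem}[\cite{SU81,Par96,CT99,Zhu10}]
\label{Thm_Compactness}
Let $(u_i)$ be a sequence of minimal maps of genus at most $\gamma$ and area at most $\Lambda$ into a closed Riemannian manifold.
Along a subsequence, the push-forwards of their area measures converge weakly to the sum of those of finitely many minimal maps, each of genus at most $\gamma$ and area at most $\Lambda$.
\end{theorem}

This is bubble tree convergence together with the energy identity.
The conformal structures are allowed to degenerate: no energy is lost in the collars because the Hopf differentials vanish.

\section{Flexibility}
\label{Sec_Flexibility}

Let $\Sigma$ be a non-degenerate embedded minimal surface for $g_0$.
Identify a neighborhood of $\Sigma$ with a disc bundle in $N$, and fix $\alpha\in(0,1)$.
By the implicit function theorem there are an open neighborhood $\sU$ of $g_0$ and a number $\rho>0$ with the following property.
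For every $g\in\sU$ there is exactly one section $\sigma_g$ of $N$ with $\|\sigma_g\|_{C^{2,\alpha}}<\rho$ whose graph is minimal for $g$.
We call this graph the \textbf{continuation} $\Sigma(g)$ of $\Sigma$.
By elliptic regularity, $g\mapsto\sigma_g$ is continuous in the $C^\infty$ topology.
After shrinking $\sU$, every $\Sigma(g)$ is non-degenerate.

The bundle projection identifies $\Sigma(g)$ with $\Sigma$.
The fibers of $N$ are transverse to $\Sigma(g)$, and this identifies its normal bundle with $N$.
The Jacobi data of the surfaces $\Sigma(g)$ thus form a continuous family $(\fa_g)_{g\in\sU}$ on $N\to\Sigma$.

\begin{prop}
\label{Prop_Flexible}
The family $(\fa_g)_{g\in\sU}$ is scalar flexible.
\end{prop}

\begin{proof}
Let $g\in\sU$.
Choose $f\in C^\infty(M)$ equal to $\frac12\dist_g(\cdot,\Sigma(g))^2$ near $\Sigma(g)$.
For small $t$ set
\[
  g_t:=(1-tf)g\in\sU.
\]
The metrics $g_t$ and $g$ agree to first order along $\Sigma(g)$.
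Hence $\Sigma(g)$ is minimal for $g_t$, and $\sigma_{g_t}=\sigma_g$ by uniqueness.
The induced metrics and the normal connection do not depend on $t$ either.
The $g_t$--area of a surface is its $g$--area minus $t$ times the integral of $f$ over it.
Therefore, the second variation in the direction $v$ changes by $-t\int|v|^2$.
This means that $\fa_{g_t}=\fa_g+t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Generic}]
Consider the space of pairs consisting of a metric and a non-degenerate embedded minimal surface, with the $C^\infty$ topology.
It is second countable, and the sets $\{(g,\Sigma(g)):g\in\sU\}$ constructed above are open in it.
Hence countably many of them cover it.
For each of these, Theorem~\ref{Thm_Meager} and Proposition~\ref{Prop_Flexible} show that $\Sigma(g)$ is weakly super-rigid outside a meager subset of $\sU$.
Remove these countably many meager sets from the comeager set in Theorem~\ref{Thm_White}.
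\end{proof}

\section{Planes near a minimal surface}
\label{Sec_Planes}

For a vector field $W$ on $M$ and a $2$--plane $\Pi\subset T_xM$, denote by $\Div_\Pi W$ the trace of $\frac12\mathscr L_Wg$ over $\Pi$.
A minimal map $u\colon S\to M$ with tangent planes $\Pi$ satisfies the first variation formula
\begin{equation}
\label{Eq_FirstVariation}
  \int_S\Div_\Pi W=0.
\end{equation}
Here and below, integrals over $S$ refer to the metric $u^*g$.
This section estimates the integrand for two choices of $W$.

Let $\Sigma$ be an embedded minimal surface.
Use the normal exponential map to identify a neighborhood of $\Sigma$ with $\{y\in N:|y|\leq r_0\}$, where $r_0$ is small.
Denote the projection to $\Sigma$ by $\pr$.
The normal connection splits each tangent vector at $y\in N_x$ into a horizontal part $\xi\in T_x\Sigma$ and a vertical part $\eta\in N_x$.
The Jacobi equation along the normal geodesics gives the usual expansion
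\begin{equation}
\label{Eq_Fermi}
\begin{aligned}
  g(\xi,\xi')&=\ip{\xi-A_y\xi}{\xi'-A_y\xi'}-\ip{\Rm(\xi,y)y}{\xi'}+O(|y|^3),\\
  g(\xi,\eta)&=O(|y|^2),\qquad g(\eta,\eta')=\ip{\eta}{\eta'}+O(|y|^2).
\end{aligned}
\end{equation}

\begin{definition}
Let $\Pi$ be a $2$--plane at $y\in N_x$ with $g$--orthonormal basis $(\xi_a+\eta_a)_{a=1,2}$.
Its \textbf{tilt} is
\[
  \theta:=\big(|\eta_1|^2+|\eta_2|^2\big)^{1/2}.
\]
The plane is \textbf{shallow} if it is the graph of some $P\in\Hom(T_x\Sigma,N_x)$ with $|P|\leq1$.
In this case it is identified with $j=(y,P)\in J$.
\end{definition}

For shallow planes $\theta$ is comparable to $|P|$.
For all other planes $\theta$ is bounded below by a positive constant.

Let $\mathsf a(j)$ be the ratio of the area element of a shallow plane to that of its projection to $T_x\Sigma$.
Since $A_y$ is trace-free, \eqref{Eq_Fermi} gives
\begin{equation}
\label{Eq_AreaElement}
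  \mathsf a(j)=1+\tfrac12q(j)+O(|j|^3).
\end{equation}

For an arbitrary plane, \eqref{Eq_Fermi} gives $\ip{\xi_a}{\xi_b}=\delta_{ab}+O(\theta^2+|y|)$.
If $B$ is the square matrix with columns $\xi_1,\xi_2$, then $B^tB$ and $BB^t$ have the same eigenvalues.
Therefore,
\begin{equation}
\label{Eq_Frame}
  \sum_{a=1}^2\xi_a\otimes\xi_a=h^{-1}+O(\theta^2+|y|).
\end{equation}

\begin{prop}
\label{Prop_Radial}
Let $Y$ be the gradient of $\frac12|y|^2$.
If $r_0$ is sufficiently small, then every plane satisfies
\[
  \Div_\Pi Y\geq\tfrac12\theta^2-C|y|^2.
\]
\end{prop}

\begin{proof}
By the Gauss lemma, $Y$ generates the fiberwise dilations.
These fix $\xi$ and scale $y$ and $\eta$.
Hence \eqref{Eq_Fermi} gives
\[
  \Div_\Pi Y=\theta^2-\sum_{a=1}^2\ip{A_y\xi_a}{\xi_a}+O(|y|^2).
\]
By \eqref{Eq_Frame} and because $A_y$ is trace-free, the sum is $O(|y|\theta^2+|y|^2)$.
\end{proof}

\begin{prop}
\label{Prop_Horizontal}
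Let $X$ be a divergence-free vector field on $\Sigma$.
The following hold, with constants depending on $X$:
\begin{enumerate}
\item Every shallow plane satisfies $\Div_\Pi\tilde X=\frac12q_X(j)+O(|j|^3)$.
\item Every plane at $y\in N_x$ satisfies
\[
  |\Div_\Pi\tilde X|\leq C\big(|\nabla X(x)|\,\theta^2+|y|\,\theta+|y|^2\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
The number $\Div_\Pi\tilde X$ is the logarithmic rate at which the flow $\Psi_t$ of $\tilde X$ changes area in $\Pi$.
The flow of $X$ preserves area on $\Sigma$.
Thus, for shallow planes,
\[
  \Div_\Pi\tilde X=D(j):=\frac{\rd}{\rd t}\Big|_{t=0}\log\mathsf a(\Psi_t\cdot j).
\]
By \eqref{Eq_AreaElement}, the smooth function $\log\mathsf a-\frac12q$ is $O(|j|^3)$.
So is its derivative along the flow, because the flow acts linearly on $J$.
In view of Definition~\ref{Def_qX}, this proves (1).

Along the zero section, $\rd\Psi_t$ is the direct sum of $\rd\psi_t$ and an isometry of the fibers.
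Hence at $y=0$ the tensor $\mathscr L_{\tilde X}g$ equals $\mathscr L_Xh$ applied to the horizontal parts.
This has two consequences.

First, every plane satisfies $|\Div_\Pi\tilde X|\leq C(|\nabla X(x)|+|y|)$.
This proves (2) for planes which are not shallow, since their tilt is bounded below.

Second, by \eqref{Eq_Frame} and $\Div X=0$,
\[
  |D(0,P)|=\Big|\sum_{a=1}^2\ip{\nabla_{\xi_a}X}{\xi_a}\Big|\leq C|\nabla X(x)||P|^2.
\]
By (1), the smooth function $D$ is $O(|j|^2)$, and so $|D(y,P)-D(0,P)|\leq C|y||j|$.
This proves (2) for shallow planes.
\end{proof}

\section{A criterion for accumulation}

This section proves Theorem~\ref{Thm_Criterion}.
It uses the standard estimates collected in Section~\ref{Sec_Estimates}.

Apply Section~\ref{Sec_Planes} to $\Sigma$ and each $g_i$.
The Jacobi data and the normal exponential maps converge smoothly to those of $g$.
Hence $r_0$ and all constants can be chosen independently of $i$.
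For large $i$, the image of $u_i$ lies in the tubular neighborhood.
We regard $|y|$ and $\theta$, formed with respect to $g_i$, as functions on $S_i$; thus $\max_{S_i}|y|=\varepsilon_i$.
We pass to subsequences without changing notation.

\begin{prop}
\label{Prop_Integral}
For large $i$,
\[
  \int_{S_i}\theta^2\leq C\varepsilon_i^2
  \quad\text{and}\quad
  \varepsilon_i^2\leq C\int_{S_i}|y|^2.
\]
\end{prop}

\begin{proof}
The first inequality follows from \eqref{Eq_FirstVariation} with $W=Y$, Proposition~\ref{Prop_Radial}, and the area bound.
Since $u_i$ is minimal, the Laplacian $\Delta=\Div\nabla$ on $S_i$ satisfies
\[
  \Delta|y|^2=2\Div_\Pi Y\geq-C|y|^2.
\]
Lemma~\ref{Lem_Monotonicity}, applied at a maximum of $|y|^2$, gives the second inequality.
\end{proof}

Given a finite set $Z\subset\Sigma$ and a small $\delta>0$, let $\Omega_\delta$ be the complement in $\Sigma$ of the closed discs of radius $\delta$ about the points of $Z$.
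The radius is measured with respect to $g$.
Decompose $S_i$ into
\[
  S_i^{>\delta}:=(\pr\circ u_i)^{-1}(\Omega_\delta)
  \quad\text{and}\quad
  S_i^{\leq\delta}:=S_i\setminus S_i^{>\delta}.
\]
For large $i$, the map $u_i$ sends $S_i^{\leq\delta}$ into the $3\delta$--neighborhood of $Z$.
Hence Lemma~\ref{Lem_Monotonicity} gives
\begin{equation}
\label{Eq_SmallArea}
  \limsup_{i\to\infty}\area(S_i^{\leq\delta})\leq C\delta^2
\end{equation}
with $C$ independent of $\delta$.

\begin{prop}
\label{Prop_Graph}
Along a subsequence there are a finite set $Z\subset\Sigma$, a finite covering map $\pi\colon\tilde\Sigma\to\Sigma\setminus Z$, radii $\delta_i\to0$, and sections $w_i$ of $\pi^*N$ over $\pi^{-1}(\Omega_{\delta_i})$ such that:
\begin{enumerate}
\item up to reparametrization, the restriction of $u_i$ to $S_i^{>\delta_i}$ is the map $w_i\colon\pi^{-1}(\Omega_{\delta_i})\to N$, and
\item on every compact subset of $\tilde\Sigma$, the sections $w_i$ are bounded in $C^2$ and tend to zero in $C^1$.
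\end{enumerate}
\end{prop}

\begin{proof}
Consider the measure on $S_i$ with density $|\II|^2$ and an additional unit mass at each branch point.
Let $\mu_i$ be its push-forward to $M$.
By \eqref{Eq_GaussBonnet} the masses of the $\mu_i$ are bounded, so we may assume that $\mu_i\to\mu$ weakly.
With $\epsilon_*$ as in Lemma~\ref{Lem_EpsilonRegularity}, the set
\[
  Z:=\{p\in\Sigma:\mu(\{p\})\geq\epsilon_*\}
\]
is finite.
Every point of $\Sigma\setminus Z$ is the center of a ball in $M$ whose $\mu_i$--measure is less than $\epsilon_*<1$ for large $i$.
Therefore, over any compact subset of $\Sigma\setminus Z$ and for large $i$, the maps $u_i$ have no branch points and their second fundamental forms are uniformly bounded.

The tilt tends to zero uniformly over such a compact set.
Indeed, unit speed geodesics of $S_i$ starting there exist for a definite time, and their acceleration in $M$ is bounded.
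If the tilt at the starting point is $\theta$, then one of them satisfies
\[
  \varepsilon_i\geq|y(t)|\geq C^{-1}\theta t-C\varepsilon_i-Ct^2.
\]
Taking $t=\sqrt{\varepsilon_i}$ shows that $\theta\leq C\sqrt{\varepsilon_i}$.

For fixed $\delta$ and large $i$, the map $\pr\circ u_i\colon S_i^{>\delta}\to\Omega_\delta$ is thus a proper local diffeomorphism.
Hence it is a covering map, and its degree is bounded because the area is.
(Degree zero is allowed here; Proposition~\ref{Prop_Limit} rules it out.)
The same holds with $\delta_i$ in place of $\delta$ if $\delta_i\to0$ slowly enough.

The inclusions $\Omega_{\delta_i}\subset\Sigma\setminus Z$ are homotopy equivalences, and $\Sigma\setminus Z$ has only finitely many covers of bounded degree up to isomorphism.
Along a subsequence, all of these covers are therefore restrictions of a single $\pi$.
This defines $w_i$.
The estimates on $|y|$, $\theta$, and $\II$ give (2).
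\end{proof}

Set $\uV:=\pi_*\underline\R$ as in Example~\ref{Ex_Cover}.

\begin{prop}
\label{Prop_Limit}
Along a subsequence, $w_i/\varepsilon_i$ converges in $C^2_{\mathrm{loc}}(\tilde\Sigma)$ to a non-zero twisted Jacobi field $v\in H(\uV)$.
\end{prop}

\begin{proof}
The section $w_i$ solves the Euler--Lagrange equation of $\int\mathsf a(jw)$ for the metric $g_i$.
The zero section is also a solution.
Hence the equation can be written as
\[
  \mathbf A_i(jw_i)\nabla^2w_i+\mathbf B_i(jw_i)\,jw_i=0,
\]
where the coefficients $\mathbf A_i$ and $\mathbf B_i$ are smooth and converge smoothly.
By \eqref{Eq_AreaElement}, evaluating the coefficients at zero gives the Jacobi operator for $g_i$.

Regard this as a linear system for $w_i$.
By interpolation, $w_i\to0$ in $C^{1,\alpha}_{\mathrm{loc}}$, so the coefficients of the system converge in $C^{0,\alpha}_{\mathrm{loc}}$ to those of $\pi^*L$.
Since $|w_i|\leq\varepsilon_i$, the interior Schauder estimates bound $w_i/\varepsilon_i$ in $C^{2,\alpha}_{\mathrm{loc}}$.
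A subsequence therefore converges in $C^2_{\mathrm{loc}}$ to a solution $v$ of $(\pi^*L)v=0$ with $|v|\leq1$.

On each compact set and for large $i$, $|\nabla w_i|\leq C\theta$ with $C$ independent of the set.
The first inequality of Proposition~\ref{Prop_Integral} thus gives $\nabla v\in L^2$.
By Proposition~\ref{Prop_Sobolev}, $v$ is a twisted Jacobi field.

Divide the second inequality of Proposition~\ref{Prop_Integral} by $\varepsilon_i^2$ and let $i\to\infty$.
By \eqref{Eq_SmallArea},
\[
  1\leq C\int_{\Omega_\delta}|v|^2+C\delta^2.
\]
For small $\delta$ this shows that $v\neq0$.
\end{proof}

The rescaled energy $\theta^2/\varepsilon_i^2$ may concentrate at $Z$.
The final step avoids this difficulty by using vector fields whose derivative vanishes there.

\begin{prop}
\label{Prop_Balanced}
The twisted Jacobi field $v$ is balanced.
\end{prop}

\begin{proof}
Let $p\in Z$.
Choose an oriented disc about $p$ which contains no other point of $Z$.
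Let $f$ be a function with compact support in this disc which, near $p$, is linear in normal coordinates for $h=g|_\Sigma$.
Denote by $X$ and $X_i$ the Hamiltonian vector fields of $f$ for the area forms induced by $g$ and $g_i$.
Then $X_i$ is divergence-free with respect to $g_i$, and $X_i\to X$ smoothly.
Moreover, $\nabla X$ vanishes on $Z$, and $X(p)$ can be prescribed arbitrarily by the choice of $f$.

By \eqref{Eq_FirstVariation},
\begin{equation}
\label{Eq_Split}
  \frac1{\varepsilon_i^2}\int_{S_i^{>\delta}}\Div_\Pi\tilde X_i
  =-\frac1{\varepsilon_i^2}\int_{S_i^{\leq\delta}}\Div_\Pi\tilde X_i.
\end{equation}
Fix $\delta$.
Over $\Omega_\delta$ we have $|jw_i|=O(\varepsilon_i)$.
By Proposition~\ref{Prop_Horizontal}(1) and Proposition~\ref{Prop_Limit}, the left-hand side of \eqref{Eq_Split} converges to $\frac12\int_{\Omega_\delta}q_X(jv)$.

For large $i$, $|\nabla X_i|\leq C\delta$ on $\Sigma\setminus\Omega_\delta$.
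By Proposition~\ref{Prop_Horizontal}(2) and the Cauchy--Schwarz inequality, the absolute value of the right-hand side of \eqref{Eq_Split} is at most
\[
  \frac C{\varepsilon_i^2}\left(
  \delta\int_{S_i}\theta^2
  +\varepsilon_i\area(S_i^{\leq\delta})^{1/2}\Big(\int_{S_i}\theta^2\Big)^{1/2}
  +\varepsilon_i^2\area(S_i^{\leq\delta})\right).
\]
By Proposition~\ref{Prop_Integral} and \eqref{Eq_SmallArea}, the upper limit of this expression is at most $C\delta$, with $C$ independent of $\delta$.
Since $jv\in L^2$, we may let $\delta\to0$ and obtain
\[
  \ip{\mathbf f_p(v)}{X(p)}=\int_\Sigma q_X(jv)=0.\qedhere
\]
\end{proof}

Propositions~\ref{Prop_Limit} and~\ref{Prop_Balanced} prove Theorem~\ref{Thm_Criterion}.\qed

\section{Conclusion of the proof}

Suppose that $n\geq5$.
Let $\sG\subset\Met(M)$ be the intersection of the comeager sets in Theorems~\ref{Thm_Generic} and~\ref{Thm_Moore}.

\begin{remark}
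\label{Rmk_Onto}
Suppose that a minimal map $u$ takes values in a closed, connected, embedded surface $\Sigma$.
Over the complement of its finitely many branch values, $u$ is a proper local diffeomorphism onto a connected surface, hence a covering map.
Therefore $\im u=\Sigma$, and the area of $u$ is an integer multiple of that of $\Sigma$.
\end{remark}

\begin{prop}
\label{Prop_Sequences}
Let $g\in\sG$, let $g_i\to g$ in $\Met(M)$, and let $\Sigma_i\in\sM(g_i;\gamma,\Lambda)$.
There is a $\Sigma\in\sM(g;\gamma,\Lambda)$ such that, along a subsequence, $\Sigma_i$ is the continuation $\Sigma(g_i)$.
\end{prop}

\begin{proof}
Write $\Sigma_i=\im u_i$, where $u_i$ has genus at most $\gamma$ and area at most $\Lambda$.

Theorem~\ref{Thm_Compactness} concerns a fixed metric, so we first reduce to that case.
Pass to a subsequence with $\|g_i-g\|_{C^i}\leq2^{-i^2}$.
Choose a smooth function $\beta\colon\R\to[0,1]$ which is supported in $(\frac34,\frac54)$ and equals one near $1$.
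The formula
\[
  \rd s^2+g+\sum_{i\geq1}\beta(2^is)(g_i-g),\qquad s\in[-1,1],
\]
defines a smooth metric on $(\R/2\mathbf Z)\times M$.
The slice $s=2^{-i}$ is a totally geodesic copy of $(M,g_i)$, so $u_i$ is a minimal map into this fixed manifold.
The limiting maps provided by Theorem~\ref{Thm_Compactness} take values in the slice $s=0$.
Hence they are minimal maps into $(M,g)$.

Along a subsequence, the area measures of the $u_i$ thus converge to a measure whose support is a finite union of elements of $\sM(g;\gamma,\Lambda)$.
Since $g\in\sG$, these are disjoint embedded surfaces.
By the lower area bound in Lemma~\ref{Lem_Monotonicity}, every neighborhood of their union contains $\Sigma_i$ for large $i$.
Since $\Sigma_i$ is connected, one of these surfaces, say $\Sigma$, satisfies $\max\dist(u_i,\Sigma)\to0$ along a subsequence.

The surface $\Sigma$ is weakly super-rigid, hence non-degenerate.
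Its continuations $\Sigma(g_i)$ converge smoothly to $\Sigma$.
Choose diffeomorphisms $f_i\to\mathrm{id}$ of $M$ with $f_i(\Sigma)=\Sigma(g_i)$.
Apply Theorem~\ref{Thm_Criterion} to the metrics $f_i^*g_i$ and the maps $f_i^{-1}\circ u_i$.
It shows that $\varepsilon_i>0$ for only finitely many $i$.
Thus $\Sigma_i\subset\Sigma(g_i)$ for large $i$, and equality holds by Remark~\ref{Rmk_Onto}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Finiteness}]
Let $g\in\sG$.
By Proposition~\ref{Prop_Sequences} with $g_i=g$, every sequence in $\sM(g;\gamma,\Lambda)$ has a constant subsequence.
Therefore, this set is finite.

Next, every $g'$ sufficiently close to $g$ satisfies
\[
  \sM(g';\gamma,\Lambda)\subset\{\Sigma(g'):\Sigma\in\sM(g;\gamma,\Lambda)\}.
\]
Otherwise, a sequence of counterexamples would contradict Proposition~\ref{Prop_Sequences}.
For $g'$ close to $g$, the finitely many surfaces on the right are embedded, non-degenerate, and pairwise disjoint.
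The conclusion of the theorem thus holds on an open neighborhood of $\sG$, and $\sG$ is dense by Baire's theorem.
Intersecting these neighborhoods over $\gamma\in\N_0$ and $\Lambda\in\N$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_Spectrum}]
A harmonic map from $S^2$ is weakly conformal, because its Hopf differential is holomorphic.
If it is non-constant and has energy at most $\Lambda$, then its image belongs to $\sM(g;0,\Lambda)$.
For $g$ as in Theorem~\ref{Thm_Finiteness}, Remark~\ref{Rmk_Onto} shows that its energy is an integer multiple of one of finitely many positive numbers.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_Negative}]
If the sectional curvature is at most $-\kappa<0$, then by \eqref{Eq_GaussBonnet} a minimal map of genus $\gamma$ has area at most $4\pi(\gamma-1)/\kappa$.
Now apply Theorem~\ref{Thm_Finiteness}.
\end{proof}

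\begin{remark}
\label{Rmk_Limits}
The hypothesis $n\geq5$ enters only through Theorem~\ref{Thm_Moore}.
For $n\in\{3,4\}$ and generic $g$, Theorems~\ref{Thm_Generic} and~\ref{Thm_Criterion} still show that every embedded minimal surface has a neighborhood which contains no other element of $\sM(g;\gamma,\Lambda)$.
In these dimensions, however, minimal surfaces can intersect, and we do not exclude necks forming at the intersections.
We also do not decide whether $\Xi(g)$ is discrete for every real analytic metric.
\end{remark}

\setcounter{section}{0}
\renewcommand{\thesection}{\arabic{part}.\Alph{section}}
\section{Standard estimates for minimal maps}
\label{Sec_Estimates}

Let $u\colon S\to(M,g)$ be a minimal map of genus $\gamma$.
Denote its second fundamental form by $\II$ and its total branching order by $b$.
The constants below are uniform for $g$ in a compact subset of $\Met(M)$.

By the Gauss equation, the curvature of $u^*g$ is $\sec_g(\Pi)-\frac12|\II|^2$.
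By the Gauss--Bonnet formula with cone points, its integral is $2\pi(2-2\gamma+b)$.
Therefore,
\begin{equation}
\label{Eq_GaussBonnet}
  2\pi b+\frac12\int_S|\II|^2=4\pi(\gamma-1)+\int_S\sec_g(\Pi).
\end{equation}

\begin{lemma}
\label{Lem_Monotonicity}
For every $\kappa\geq0$ there are $r_1,C>0$ with the following property.
Let $f\in C^\infty(S)$ satisfy $f\geq0$, and $\Delta f\geq-\kappa f$ away from the branch points.
For $x\in M$ and $0<r\leq r_1$,
\[
  \frac1{r^2}\int_{u^{-1}(B_r(x))}f\leq C\int_Sf.
\]
If $x=u(\zeta)$ for some $\zeta\in S$, then the left-hand side is at least $f(\zeta)/C$.
\end{lemma}

\begin{proof}
Set $\varrho:=\dist(u,x)$ and $I(r):=\int_{\{\varrho<r\}}f$.
By minimality, $\Delta(\frac12\varrho^2)\geq2-C\varrho^2$ where $\varrho\leq r_1$.
Green's formula is conformally invariant, so it holds across the branch points.
Apply it to $f$ and $\frac12(\varrho^2-r^2)$, and use the coarea formula.
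For almost every $r$ this gives
\[
  (2-Cr^2)I(r)
  \leq\frac12\int_{\{\varrho<r\}}(\varrho^2-r^2)\Delta f+r\int_{\{\varrho=r\}}f|\nabla\varrho|
  \leq\frac{\kappa r^2}2I(r)+rI'(r).
\]
Since $I$ is non-decreasing, so is $e^{Cr^2}r^{-2}I(r)$ after enlarging $C$.
If $x=u(\zeta)$, then its limit as $r\to0$ is at least $\pi f(\zeta)$.
Both assertions follow.
\end{proof}

\begin{lemma}[cf.~\cite{CS85}]
\label{Lem_EpsilonRegularity}
There are $\epsilon_*\in(0,1)$ and $r_2,C>0$ with the following property.
Let $r\leq r_2$.
If $u^{-1}(B_{2r}(x))$ contains no branch point and the integral of $|\II|^2$ over it is at most $\epsilon_*$, then $|\II|\leq C/r$ on $u^{-1}(B_r(x))$.
\end{lemma}

\begin{proof}
The usual argument works in every codimension.
If the assertion fails, then there is a sequence of examples in which $r\to0$, the integral tends to zero, and the maximum of $(2r-\dist(u,x))|\II|$ tends to infinity.
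Rescale so that $|\II|=1$ at a point where this maximum is attained.
Then $|\II|\leq2$ on intrinsic balls about this point whose radii tend to infinity, and the ambient metrics converge to the Euclidean one.
Near this point the surfaces are thus minimal graphs over a disc of fixed radius, bounded in $C^2$.
By elliptic regularity a subsequence converges smoothly on a smaller disc.
The limit has $|\II|=1$ at the origin and $\int|\II|^2=0$, a contradiction.
\end{proof}

\end{document}
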